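\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\bN}{\overline N}

\begin{document}

\title{Aubert duals of unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be an irreducible unitary smooth representation of a connected reductive group
over a non-archimedean local field. We prove that the Aubert--Zelevinsky dual of $\pi$ is
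unitary. There are no restrictions on the group, the characteristic or the residual
characteristic. The dual is an Ext-group with values in the Hecke algebra. We compute this
group with a projective resolution of minimal length, obtained by shrinking the
Schneider--Stuhler coefficient system, and construct an invariant inner product on it.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $L$ be the group of rational points of a connected reductive group over a
non-archimedean local field $\mathbb F$. The alternating sum of the functors
$\mc I_P^L \circ r_P^L$, taken over the standard parabolic subgroups $P$, sends an
irreducible smooth representation $\pi$ of $L$ to plus or minus an irreducible
representation $\hat \pi$ \cite{Aub,ScSt}. This involution is known as Aubert--Zelevinsky
duality. It interchanges the trivial and the Steinberg representation, so it does not
preserve temperedness. It has long been conjectured to preserve unitarity, and the purpose
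of this paper is to prove that conjecture.

\begin{thmintro}\label{thm:A}
(See Theorem \ref{thm:main}.)\\
An irreducible smooth representation $\pi$ of $L$ is unitary if and only if $\hat \pi$ is
unitary.
\end{thmintro}

For $GL_n (\mathbb F)$ this was conjectured by Bernstein \cite{Ber1} and proved by Tadi\'c
\cite{Tad1}. Barbasch and Moy \cite{BaMo1,BaMo2} treated Iwahori-spherical representations
of split groups. They showed that unitarity is detected by the Iwahori--Hecke algebra, on
which the duality comes from an automorphism that respects the *-operation (cf.
\cite{Kat}). Their criterion was extended to other types in \cite{BaCi,Ciu}. To apply it to
the duality one needs a type whose Hecke algebra is known as a *-algebra. General results of
that kind, such as \cite{AFMO}, require tameness hypotheses. For classical groups there are
also results based on explicit constructions or classification, for instance on duals of
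strongly positive discrete series \cite{Han}, in small corank \cite{Tad2,LLW} and under
parity conditions \cite{AtMi,Lo}. To our knowledge, for general $L$ it was not known even
that the duals of square-integrable representations are unitary, although Arthur's
conjectures predict this.

Our starting point is the theorem of Bernstein and of Schneider and Stuhler which realizes
$\hat \pi$ as the only nonzero group $\Ext^n_L (\tilde \pi, C_c^\infty (L))$, where
$\tilde \pi$ is the contragredient. Our treatment of this group resembles the way in which Opdam
and Solleveld \cite{OpSo2} computed the Ext-groups between tempered representations. They
pass to a much smaller Morita equivalent algebra, over which a Koszul complex provides an
explicit resolution of the shortest possible length. Their reduction goes through the
Schwartz algebra and is therefore confined to tempered representations. We need one that
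applies to all representations and remembers inner products, and we obtain it from
self-adjoint idempotents attached to the Bruhat--Tits building $\mc B$. The part of the
Koszul complex is then played by the cell complex of a Euclidean space, as in the
resolutions for affine Hecke algebras from \cite{OpSo1}.
\vspace{2mm}

We describe the two main steps. Let $G$ be the open normal subgroup of $L$ formed by the
elements that are killed by all unramified characters and preserve the types of the facets
of $\mc B$. We consider $G$-equivariant families of central idempotents $\ep_x$ in the Hecke
algebras of the stabilizers $G_x$, constant on the cells of a subdivision of $\mc B$, such
that
\[
\ep_x \ep_z \ep_y = \ep_x \ep_y \qquad \text{whenever } z \in [x,y] .
\]
The precise definition is in Section \ref{sec:systems}. The dimension of such a system is
the largest dimension of a cell on which it is nonzero. In Section \ref{sec:shrink} we
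single out the complete systems. Roughly speaking, these are the systems whose members on
cells of maximal dimension continue uniquely along the affine spans of those cells.

\begin{thmintro}\label{thm:B}
(See Theorems \ref{thm:complete} and \ref{thm:res}.)\\
Let $V$ be an irreducible admissible $G$-representation. There is a complete system, of
dimension $d$ say, such that the cellular chain complex
\[
0 \to \bigoplus_{\dim \sigma = d} \ep_\sigma V \to \cdots \to
\bigoplus_{\dim \sigma = 0} \ep_\sigma V \to V \to 0
\]
is a projective resolution of $V$.
\end{thmintro}

The systems are variants of those of Meyer and Solleveld \cite{MeSo}, who axiomatized the
coefficient systems of \cite{ScSt}. Subdivided buildings were used for related purposes in
\cite{BKV,BeSa}. We start from the Moy--Prasad filtration and lower the dimension by a
minimization which resembles the definition of depth in \cite{MoPr}. The quantity that we
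minimize measures how far a representation of $G_x$ is from being parahorically induced, in
the sense of \cite{Dat,CMO}. For supercuspidal $V$ one finds $d = 0$, so that the resolution
exhibits $V$ as a compactly induced representation. In relative rank one that is a theorem
of Weissman \cite{Wei}, and the idea of collapsing a coefficient system on a tree appears in
\cite{JoWe}. Here Theorem \ref{thm:B} only serves as a tool for the next result.

\begin{thmintro}\label{thm:C}
(See Theorem \ref{thm:form}.)\\
If $V$ in Theorem \ref{thm:B} is unitary, then $\Ext^d_G (V, C_c^\infty (G))$ is nonzero and
unitary.
\end{thmintro}

The Hermitian form is built one wall at a time, by a construction which for the Iwahori
subgroup reduces to the Iwahori--Matsumoto involution. Its positivity follows from a
criterion of Barbasch--Moy type (Proposition \ref{prop:crit}), which we prove with a
convexity argument in $\mc B$ instead of signature characters. Apart from the description of
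$\hat \pi$ as an Ext-group, the proof of Theorem \ref{thm:A} uses only Bruhat--Tits theory
and the representation theory of compact groups.

\section{The building}

In this section we fix notation and collect the facts about buildings that we need. They
can be found in \cite{KaPr}, \cite{MoPr} and \cite[Chapter I]{ScSt}. All representations are
smooth and complex, and unitary means that there is an invariant inner product.

Let $\mc B$ be the reduced Bruhat--Tits building of $L$, a locally finite CAT(0) complex.
Let $L^1$ be the intersection of the kernels of the unramified characters of $L$, and let
$G \subset L^1$ be the finite index subgroup of type-preserving elements. It acts strongly
transitively on $\mc B$. The stabilizer $G_x$ of $x \in \mc B$ is compact and open, fixes
the closure of the facet of $x$ pointwise, and is transitive on the apartments containing
$x$.

Fix a maximal split torus $A$, with apartment $\mc A$. All our Levi subgroups $M$ contain
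$A$. We write $\mc P (M)$ for the set of parabolic subgroups $P = MN$ with Levi factor $M$,
and $\overline P = M \bN$ for the opposite of $P$. Let $\mathfrak a_M$ be the space of
translations of $\mc A$ on which the roots of $M$ vanish.

For $x \in \mc B$ and $t \geq 0$ let $G_{x,t+}$ be the Moy--Prasad group. For $x \in \mc A$
and $MN \in \mc P (M)$ we put $N_{x,t} = N \cap G_{x,t+}$. These groups have the following
properties.
\begin{itemize}
\item[(B1)] The $G_{x,t+}$ are open normal subgroups of $G_x$, depend equivariantly on $x$,
and form a neighborhood basis of 1 as $t \to \infty$. If $(y,s)$ is close enough to $(x,t)$,
then $G_{x,t+} \subset G_{y,s+}$.
\item[(B2)] $G_{x,t+} = \bN_{x,t} (M \cap G_{x,t+}) N_{x,t}$. The group $N_{x,t}$ is
generated by the affine root subgroups $U_a$ such that $a(x) > t$ and the gradient of $a$ is
a root of $N$.
\item[(B3)] If all affine roots that vanish at $x$ have their gradient among the roots of
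$M$, then $G_x = \bN_{x,0} (M \cap G_x) N_{x,0}$.
\end{itemize}
The groups $M \cap G_x$ and $M \cap G_{x,t+}$ do not change when $x$ is translated by
$\mathfrak a_M$.

\subsection{Cells}

A \emph{subdivision} is a locally finite set of affine hyperplanes in $\mc A$ which contains
the walls, is stable under the affine Weyl group, and consists of hyperplanes parallel to
walls. It cuts $\mc A$ into relatively open convex polytopes. Their $G$-translates form a
partition of $\mc B$ into \emph{cells}, with finitely many $G$-orbits. The group $G_x$ is
constant on a cell $\sigma$. We denote it by $G_\sigma$; it is also the setwise stabilizer
of $\sigma$.

The affine span of a cell $\tau$ in an apartment is called a \emph{flat} of $\tau$. It is a
union of cells. For $\tau \subset \mc A$ we denote the flat in $\mc A$ by $\mc A_\tau$. It
is an orbit of $\mathfrak a_M$, where $M = M(\tau)$ is the Levi subgroup whose roots are
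those that are constant on $\tau$. By (B3)
\begin{equation}\label{eq:iwahori}
G_\tau = \bN_\tau M_\tau N_\tau , \qquad M_\tau = M \cap G_\tau, \quad
N_\tau = N_{x,0} \; (x \in \tau),
\end{equation}
for every $MN \in \mc P (M)$. The group $M_\tau$ is the same for all open cells of
$\mc A_\tau$. For $x \in \overline \tau$ the group $G_{x,t+}$ is a normal subgroup of
$G_\tau$, by (B1).

Let $\sigma, \tau$ be cells, and choose an apartment that contains both. The \emph{gate}
$\sigma \tau$ is the cell that has the same position as $\tau$ with respect to the
hyperplanes containing $\sigma$, and the same position as $\sigma$ with respect to all other
hyperplanes. For any $x \in \sigma$ and $y \in \tau$ it contains the points of $(x,y]$ close
to $x$. Hence it does not depend on the apartment, it has $\sigma$ as a face, and
\begin{equation}\label{eq:gategroup}
G_\sigma \cap G_\tau = G_{\sigma \tau} \cap G_\tau .
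\end{equation}
If $\sigma$ lies in a flat of $\tau$, then $\sigma \tau$ is open in that flat.

\subsection{Idempotents}

Let $\mc H (G) = C_c^\infty (G)$ be the Hecke algebra, with its usual *-operation. A
projection is a self-adjoint idempotent, and $p \leq q$ means $pq = p$. For a compact open
subgroup $K$ and $\rho \in \Irr (K)$, let $e_\rho \in \mc H (K) \subset \mc H (G)$ be the
corresponding central projection of $\mc H (K)$.

\begin{lem}\label{lem:idem}
Let $K,K'$ be compact open subgroups of $G$ and put $J = K \cap K'$.
\enuma{
\item Let $p \in \mc H (K)$ and $p' \in \mc H (K')$ be projections that commute with $J$.
Then $p p' = 0$ if and only if $\Hom_J (p \kappa, p' \kappa') = 0$ for all
$\kappa \in \Irr (K)$ and $\kappa' \in \Irr (K')$.
\item Suppose that $K' \subset K$ and that $\kappa \in \Irr (K)$ contains
$\rho \in \Irr (K')$. Then $c = \sum_{g \in K/K'} g e_\rho g^{-1}$ is central in
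$\mc H (K)$, and $c e_\kappa$ is a positive multiple of $e_\kappa$.
}
\end{lem}
\begin{proof}
(a) The map $f \mapsto f(1)$ is a faithful positive trace on $\mc H (G)$. So $pp' = 0$ if
and only if $(pp')(1) = \int_J p(j) p'(j^{-1}) \, \mathrm d j$ vanishes. By Fourier
inversion on $K$, the function $j \mapsto p(j^{-1})$ on $J$ is a combination with positive
coefficients of the characters of the $p \kappa$, and likewise for $p'$. Now use the
orthogonality relations for $J$.\\
(b) The element $c$ is invariant under conjugation by $K$, and it acts on $\kappa$ as a sum
of nonzero orthogonal projections.
\end{proof}

We say that $\rho \in \Irr (G_x)$ and $\rho' \in \Irr (G_y)$ are \emph{linked} if
$e_\rho e_{\rho'} \neq 0$. By the lemma this is equivalent to
$\Hom_{G_x \cap G_y} (\rho,\rho') \neq 0$.

\section{Groups with an Iwahori decomposition}

The first lemma of this section is well known, see \cite{Dat,CMO}. Let $J$ be a compact open
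subgroup of $G$ with $J = \bN_J M_J N_J$, where the subscript denotes intersection with $J$.
For $\mu \in \Irr (M_J)$ we put
\[
I(\mu) = \Ind_{M_J N_J}^J \mu , \qquad \overline I (\mu) = \Ind_{M_J \bN_J}^J \mu .
\]

\begin{lem}\label{lem:parahoric}
\enuma{
\item If $\mu \not\cong \mu'$, then $I(\mu)$ and $\overline I (\mu')$ are disjoint. The
representations $I(\mu)$ and $\overline I (\mu)$ have exactly one common constituent
$i_J (\mu)$, and it occurs once in each.
\item Suppose that $\theta \in \Irr (J)$ has nonzero $N_J$-fixed vectors and nonzero
$\bN_J$-fixed vectors. Then $\theta \cong i_J (\mu)$ for some $\mu$, and
$\theta^{N_J} \cong \mu \cong \theta^{\bN_J}$.
}
\end{lem}
\begin{proof}
The restriction of $I(\mu)$ to $M_J \bN_J$ is induced from $M_J$, so its space of
$\bN_J$-coinvariants is $\mu$. By Frobenius reciprocity
$\Hom_J (I(\mu), \overline I (\mu')) \cong \Hom_{M_J} (\mu,\mu')$, which gives (a). The
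multiplicity of $\theta$ in $I(\mu)$ equals that of $\mu$ in $\theta^{N_J}$, and similarly
for $\overline I (\mu)$. Hence (b) follows from (a).
\end{proof}

\begin{lem}\label{lem:indep}
Let $\tau \subset \mc A$ be a cell, $M = M(\tau)$, $\rho \in \Irr (G_\tau)$,
$x \in \overline \tau$ and $t \geq 0$. Suppose that, for one $MN \in \mc P (M)$,
\begin{equation}\label{eq:split}
\rho^{N_{x,t}} \neq 0 \quad \text{and} \quad \rho^{\bN_{x,t}} \neq 0 .
\end{equation}
Then \eqref{eq:split} holds for all $MN \in \mc P (M)$. If moreover $x \in \tau$ and
$t = 0$, then the $M_\tau$-representation $\rho_M := \rho^{N_\tau}$ is irreducible and, up
to isomorphism, independent of $N$.
\end{lem}
\begin{proof}
Put $J = G_{x,t+}$. Choose constituents $\theta_1, \theta_2$ of $\rho |_J$ with
$\theta_1^{N_J} \neq 0$ and $\theta_2^{\bN_J} \neq 0$. By Clifford theory and
\eqref{eq:iwahori} we have $\theta_2 = \bar n m n \cdot \theta_1$ with
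$\bar n \in \bN_\tau$, $m \in M_\tau$, $n \in N_\tau$. Since $mn$ normalizes $N_J$ and
$\bar n$ normalizes $\bN_J$, the constituent
$\theta = mn \cdot \theta_1 = \bar n^{-1} \cdot \theta_2$ has nonzero fixed vectors under
both groups.

Let $MN' \in \mc P (M)$ be adjacent to $MN$. Both lie in a parabolic subgroup $M_1 N_1$ such
that $N = (N \cap M_1) N_1$ and $N' = (\bN \cap M_1) N_1$. These decompositions are
compatible with intersection with $J$. Lemma \ref{lem:parahoric}.b for $M_1 N_1$ shows that
the spaces of invariants of $N_1 \cap J$ and of $\bN_1 \cap J$ in $\theta$ are isomorphic as
representations of $M_1 \cap J$. Taking invariants under $\bN \cap M_1 \cap J$, respectively
$N \cap M_1 \cap J$, we obtain isomorphisms of $M_J$-representations
\[
\theta^{N'_J} \cong \theta^{\bN_J} \quad \text{and} \quad
\theta^{N_J} \cong \theta^{\overline{N'}_J} .
\]
Any two elements of $\mc P (M)$ are joined by a chain of adjacent ones, so the first claim
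follows. For the second, use the same argument with $J = G_\tau$ and $\theta = \rho$.
\end{proof}

If \eqref{eq:split} holds we call $\rho$ \emph{$(x,t)$-split}. If it holds with $x \in \tau$
and $t = 0$, we simply call $\rho$ \emph{split}. We extend these notions to all cells of
$\mc B$ by conjugation with $G$. This is unambiguous, because an element of $G$ that moves
$\tau \subset \mc A$ into $\mc A$ lies in $N_G (A) G_\tau$.

\begin{lem}\label{lem:prop}
Let $\tau \subset \mc A$ be a cell, $M = M(\tau)$, and let $\tau'$ be an open cell of
$\mc A_\tau$. Let $\rho \in \Irr (G_\tau)$ and $\rho' \in \Irr (G_{\tau'})$.
\enuma{
\item Suppose that $\rho$ and $\rho'$ are linked, and that $MN \in \mc P (M)$ satisfies
$\bN_\tau \subset G_{\tau'}$. If $x \in \overline \tau$ and $\rho^{N_{x,t}} \neq 0$, then
$\rho'$ has a nonzero vector fixed by $N_{x,t} \cap G_{\tau'}$.
\item If $\rho$ and $\rho'$ are split, then
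$\dim \Hom_{G_\tau \cap G_{\tau'}} (\rho,\rho') = \dim \Hom_{M_\tau} (\rho_M, \rho'_M)$.
}
\end{lem}
\begin{proof}
Put $J = G_\tau \cap G_{\tau'}$.\\
(a) The space $\rho^{N_{x,t}}$ is stable under $M_\tau N_\tau$, so by \eqref{eq:iwahori} its
$\bN_\tau$-translates span $\rho$. As $\bN_\tau \subset J$, a nonzero $J$-homomorphism
$\rho \to \rho'$ cannot vanish on $\rho^{N_{x,t}}$.\\
(b) Pick $x \in \tau$, $x' \in \tau'$ and $MN \in \mc P (M)$ with $\alpha (x - x') \geq 0$
for all roots $\alpha$ of $N$. Then $N_{\tau'} \subset N_\tau$ and
$\bN_\tau \subset \bN_{\tau'}$, so $J = \bN_\tau M_\tau N_{\tau'}$. As in (a), $\rho |_J$ is
generated by the $N_J$-fixed subspace $\rho^{N_\tau} \cong \rho_M$. Therefore it embeds in
$I(\rho_M)$. It also has nonzero $\bN_J$-fixed vectors, so it contains $i_J (\rho_M)$.
Symmetrically $\rho' |_J$ embeds in $\overline I (\rho'_M)$ and contains $i_J (\rho'_M)$.
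Now apply Lemma \ref{lem:parahoric}.a.
\end{proof}

\section{Systems of idempotents}
\label{sec:systems}

A \emph{system} $S$ consists of a finite set $S_x \subset \Irr (G_x)$ for every
$x \in \mc B$, such that the projections $\ep_x = \sum_{\rho \in S_x} e_\rho$ satisfy the
following conditions.
\begin{itemize}
\item[(S1)] $g \ep_x g^{-1} = \ep_{gx}$ for $g \in G$, and $S_x$ is constant on the cells of
some subdivision. We write $S_\sigma$ and $\ep_\sigma$ for the values on a cell $\sigma$.
\item[(S2)] $\ep_\tau \leq \ep_\sigma$ if $\sigma$ is a face of $\tau$. Equivalently,
$S_\sigma$ contains every irreducible $G_\sigma$-representation in which a member of
$S_\tau$ occurs.
\item[(S3)] $\ep_x \ep_z \ep_y = \ep_x \ep_y$ for all $x,y \in \mc B$ and $z \in [x,y]$.
\end{itemize}
The \emph{dimension} $d$ of a nonempty system is the largest dimension of a cell $\tau$ with
$S_\tau \neq \emptyset$. The pairs $(\tau,\rho)$ with $\dim \tau = d$ and $\rho \in S_\tau$
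are the \emph{top members} of $S$. We call $S$ \emph{pure} if for every $x$ and every
$\kappa \in S_x$ there is a top member $(\tau,\rho)$ such that $x \in \overline \tau$ and
$\kappa$ contains $\rho$. A $G$-representation $V$ is \emph{generated by} $S$ if
$V = \sum_x \ep_x V$. For irreducible $V$ this just means that some $\ep_x V$ is nonzero.

\begin{lem}\label{lem:MP}
Every irreducible $G$-representation is generated by a system.
\end{lem}
\begin{proof}
Fix $r > 0$ and put $S_x = \Irr (G_x / G_{x,r+})$, so that $\ep_x$ is the normalized Haar
measure of $G_{x,r+}$. Conditions (S1) and (S2) follow from (B1) and (B2), for the
subdivision by the walls and the hyperplanes $a = r$, with $a$ an affine root. For (S3) we
may assume that $x,y \in \mc A$. Choose a minimal parabolic subgroup $MN$ with
$\alpha (x-y) \geq 0$ for all roots $\alpha$ of $N$. Then $G_{z,r+}$ is the product of
$MN \cap G_{z,r+} \subset G_{x,r+}$ and $\bN_{z,r} \subset G_{y,r+}$, which gives (S3). For
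large $r$ this system acts nontrivially on the given representation.
\end{proof}

\begin{lem}\label{lem:gate}
Let $S$ be a system of dimension $d$.
\enuma{
\item $\ep_\sigma \ep_\tau = \ep_{\sigma \tau} \ep_\tau$ for all cells $\sigma,\tau$.
\item If $\dim \tau = d$ and $\ep_\sigma \ep_\tau \neq 0$, then $\sigma$ lies in the flat of
$\tau$ in any apartment containing both. In particular $\dim \sigma \tau = d$.
\item $S$ is the disjoint union of a pure system $S^+$ of dimension $d$ and a system $S^-$
which is empty or has smaller dimension.
}
\end{lem}
\begin{proof}
(a) By (S3) and (S2), $\ep_\sigma \ep_\tau = \ep_\sigma \ep_{\sigma \tau} \ep_\tau =
\ep_{\sigma \tau} \ep_\tau$.\\
(b) Taking adjoints and using (a), we see that $\ep_{\tau \sigma} \neq 0$. As $\tau$ is a
face of $\tau \sigma$ and has the maximal dimension, $\tau \sigma = \tau$. So every segment
from $\tau$ to $\sigma$ begins inside $\tau$.\\
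(c) Let $S_x^+$ consist of those $\kappa \in S_x$ that contain a top member $(\tau,\rho)$
with $x \in \overline \tau$, and let $S_x^-$ be its complement. Suppose that
$\kappa \in S_x^+$ is linked to $\kappa' \in S_\sigma$. By Lemma \ref{lem:idem}.b,
$e_{\kappa'} e_\rho \neq 0$ for some top member $(\tau,\rho)$. By (a) and (b),
$e_{\kappa'} \ep_{\sigma \tau} \neq 0$ and $\dim \sigma \tau = d$. Hence
$\kappa' \in S_\sigma^+$. This proves that $\ep_x^+ \ep_y^- = 0$ for all $x,y$, in the
obvious notation. It follows that (S2) and (S3) hold for $S^+$ and $S^-$ separately.
\end{proof}

The next result provides both the Morita reduction and the unitarity criterion. Part (a) is
analogous to a theorem in \cite{MeSo}.

\begin{prop}\label{prop:crit}
Let $S$ be a pure system of dimension $d$, and let $V$ be a $G$-representation generated by
$S$.
\enuma{
\item Every subquotient of $V$ is generated by $S$. In particular, every nonzero subquotient
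contains a top member of $S$.
\item A $G$-invariant Hermitian form on $V$ is positive definite as soon as it is positive
definite on $\ep_\tau V$ for every $d$-cell $\tau$.
}
\end{prop}
\begin{proof}
Fix $o \in \mc B$. For a cell $\sigma$ let $x_\sigma$ be the point of $\overline \sigma$
nearest to $o$, and let $r(\sigma)$ be its distance to $o$. Call $\sigma$ critical if
$x_\sigma \in \sigma$. For such $\sigma$ we define
\[
p_\sigma = \ep_\sigma - \sup \{ \ep_\tau : \sigma \subset \overline \tau ,\
r(\tau) < r(\sigma) \} ,
\]
where the supremum of projections is taken in the finite dimensional $C^*$-algebra
$\ep_\sigma \mc H (G_\sigma)$.

Let $\sigma \neq \sigma'$ be critical, with $r(\sigma') \leq r(\sigma)$. Since $\mc B$ is
CAT(0), the interior points of $[x_\sigma, x_{\sigma'}]$ are strictly closer to $o$ than
$x_\sigma$. Hence $r(\sigma \sigma') < r(\sigma)$, and Lemma \ref{lem:gate}.a gives
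$p_\sigma \ep_{\sigma'} = p_\sigma \ep_{\sigma \sigma'} \ep_{\sigma'} = 0$. Thus the
projections $p_\sigma$ are mutually orthogonal.

If $\sigma$ is critical, then $\ep_\sigma V$ is spanned by $p_\sigma V$ and spaces
$\ep_\tau V$ with $r(\tau) < r(\sigma)$. For any cell $\tau$, the face $\sigma$ that
contains $x_\tau$ is critical, with $r(\sigma) = r(\tau)$ and
$\ep_\tau V \subset \ep_\sigma V$. A ball meets only finitely many cells, so induction on
$r$ shows that
\begin{equation}\label{eq:decomp}
V = \bigoplus\nolimits_{\sigma \text{ critical}} p_\sigma V .
\end{equation}
(a) By \eqref{eq:decomp} every $v \in V$ equals the finite sum $\sum_\sigma p_\sigma v$.
Hence every subrepresentation of $V$ is generated by $S$, and this property passes to
quotients. The last assertion follows from purity.\\
(b) The decomposition \eqref{eq:decomp} is orthogonal for any invariant Hermitian form $h$,
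so it suffices to show that $h$ is positive definite on each $\ep_\sigma V$. This space is
the orthogonal sum of the $\kappa \otimes \Hom_{G_\sigma}(\kappa,V)$ with
$\kappa \in S_\sigma$. On such a summand $h$ is the tensor product of an inner product on
$\kappa$ and a Hermitian form $h_\kappa$. By purity $\ep_\tau \kappa \neq 0$ for some
$d$-cell $\tau$ with face $\sigma$. Positivity of $h$ on $\ep_\tau V$ therefore forces
$h_\kappa$ to be positive definite.
\end{proof}

\section{Reduction of the dimension}
\label{sec:shrink}

Let $S$ be a system of dimension $d$ and let $t \geq 0$. We define $S_x^t \subset S_x$ as
the set of those $\kappa \in \Irr (G_x)$ for which there is a top member $(\tau,\rho)$ of
$S$ such that $x \in \overline \tau$, $\kappa$ contains $\rho$ and $\rho$ is $(x,t)$-split.

\begin{prop}\label{prop:shrink}
$S^t$ is a system.
\end{prop}
\begin{proof}
Condition (S1) holds after we add the hyperplanes $a = t$, for all affine roots $a$, to the
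subdivision. If $x'$ lies in the closure of the new cell of $x$, then
$G_{x',t+} \subset G_{x,t+}$. So an $(x,t)$-split representation is also $(x',t)$-split,
which gives (S2).

In the rest of the proof, cells and the projections $\ep$ refer to $S$. Let $z \in [x,y]$,
$\kappa_1 \in S_x^t$, $\kappa_2 \in S_y^t$ and $\kappa \in S_z$, and suppose that
$e_{\kappa_1} e_\kappa e_{\kappa_2} \neq 0$. Since $S$ satisfies (S3), it suffices to show
that $\kappa \in S_z^t$.

By Lemma \ref{lem:idem}.b there are top members $(\tau_1,\rho_1)$ and $(\tau_2,\rho_2)$,
respectively $(x,t)$-split and $(y,t)$-split, with $e_{\rho_1} e_\kappa e_{\rho_2} \neq 0$.
We may assume that $\tau_1$ and $\tau_2$ lie in $\mc A$. Let $\sigma$ be the cell of $z$ and
put $\tau' = \sigma \tau_1$, $\tau'' = \sigma \tau_2$. By Lemma \ref{lem:gate} these are
open cells of $\mc A_{\tau_1}$ and $\mc A_{\tau_2}$, and there are $\rho' \in S_{\tau'}$ and
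$\rho'' \in S_{\tau''}$ with
\[
e_{\rho_1} e_{\rho'} e_\kappa e_{\rho''} e_{\rho_2} \neq 0 .
\]
The three middle factors lie in $\mc H (G_z)$, where $e_\kappa$ is central. Hence $\kappa$
contains $\rho'$, and consecutive terms of the sequence $\rho_1, \rho', \rho'', \rho_2$ are
linked. By Lemma \ref{lem:gate}.b all four cells have the same flat in $\mc A$. Let $M$ be
the associated Levi subgroup.

Choose $x_1 \in \tau_1$ and $y_1 \in \tau_2$ so close to $x$ and $y$ that every root which
is negative on $x-y$ is negative on $x_1 - y_1$. Choose $MN \in \mc P (M)$ such that all
roots of $N$ are nonnegative on $x_1 - y_1$. They are then nonnegative on $x-y$, so
\begin{equation}\label{eq:incl1}
N_{z,t} \subset N_{x,t} , \qquad \bN_{z,t} \subset \bN_{y,t} .
\end{equation}
We claim that also
\begin{equation}\label{eq:incl2}
N_{\tau_2} \subset N_{\tau''} \subset N_{\tau'} , \qquad \bN_{\tau_1} \subset \bN_{\tau'} .
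\end{equation}
Let $a$ be an affine root whose gradient is a root of $N$. If $a > 0$ on $\tau_2$, then
$a > 0$ on $\tau_1$ and $a(z) \geq 0$. So $a$ is positive on both gates $\tau'$ and
$\tau''$. If $a > 0$ on $\tau''$, then $a(z) > 0$ or $a > 0$ on $\tau_2$, and in both cases
$a > 0$ on $\tau'$. This proves the first two inclusions, and the third is symmetric to the
first.

Now we apply Lemma \ref{lem:prop}.a three times, using \eqref{eq:incl1}, \eqref{eq:incl2}
and $G_{z,t+} \subset G_{\tau'} \cap G_{\tau''}$. From $\rho_1$ we deduce that $\rho'$ has a
nonzero $N_{z,t}$-fixed vector. Replacing $N$ by $\bN$ and starting from $\rho_2$, we deduce
first that $\rho''$ and then that $\rho'$ has a nonzero $\bN_{z,t}$-fixed vector. So $\rho'$
is $(z,t)$-split and $\kappa \in S_z^t$.
\end{proof}

Notice that $N$ in this proof depends on $x$ and $y$. That is why Lemma \ref{lem:indep} is
needed.

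We call a system of dimension $d$ \emph{complete} if it is pure and, for every top member
$(\tau,\rho)$ and every $d$-cell $\tau'$ in a flat of $\tau$,
\begin{equation}\label{eq:complete}
\sum\nolimits_{\rho' \in S_{\tau'}} \dim \Hom_{G_\tau \cap G_{\tau'}} (\rho,\rho') = 1 .
\end{equation}

\begin{thm}\label{thm:complete}
Every irreducible $G$-representation $V$ is generated by a complete system.
\end{thm}
\begin{proof}
By Lemma \ref{lem:MP} there is a system $S$ that generates $V$. Choose one of the smallest
possible dimension $d$. By Lemma \ref{lem:gate}.c, every system of dimension $d$ that
generates $V$ has a top member which occurs in $V$.

For a top member $(\tau,\rho)$ of $S$, the set of
$(x,t) \in \overline \tau \times [0,\infty)$ for which $\rho$ is $(x,t)$-split is closed and
nonempty, by (B1). The top members form finitely many $G$-orbits. Hence there is a smallest
$t \geq 0$ such that some top member occurring in $V$ is $(x,t)$-split for some $x$.

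The system $S^t$ generates $V$, so it has dimension $d$ and one of its top members occurs in
$V$. This yields a top member $(\tau,\rho)$ of $S$ which occurs in $V$ and is $(x,t)$-split
for all $x$ in a nonempty open subset of $\tau$. Choose $x$ in that subset with
$a(x) \neq t$ for all affine roots $a$ that are not constant on $\tau$. If $t$ were
positive, then $N_{x,s} = N_{x,t}$ for all $s$ slightly smaller than $t$ and all
$M(\tau) N \in \mc P (M(\tau))$, which contradicts the minimality of $t$. So $t = 0$.
Replacing $S$ by $(S^0)^+$, we may assume that $S$ is pure and that all its top members are
split.

It remains to check \eqref{eq:complete}. We may assume that $\tau \subset \mc A$ and
$\tau' \subset \mc A_\tau$. Put $M = M(\tau)$. By Lemmas \ref{lem:prop}.b and
\ref{lem:parahoric}.b the sum is at most 1, and it equals 1 if $\rho'_M \cong \rho_M$ for
some $\rho' \in S_{\tau'}$. The elements $b \in G$ that lie in the split center of $M$ act
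on $\mc A_\tau$ through a cocompact lattice of translations, and
$(b \cdot \rho)_M \cong \rho_M$. Take a line in $\mc A_\tau$ through a point of $\tau'$,
such that both half-lines are dense modulo this lattice. That point then lies on a segment
from $b \tau$ to $b' \tau$, for suitable $b,b'$. By Lemma \ref{lem:prop}.b the
representations $b \cdot \rho$ and $b' \cdot \rho$ are linked. By (S3), $b \cdot \rho$ is
linked to some $\rho' \in S_{\tau'}$, and by Lemma \ref{lem:prop}.b again
$\rho'_M \cong \rho_M$.
\end{proof}

\section{Resolutions and Ext-groups}

Throughout this section $S$ is a complete system of dimension $d$. Let $(\tau,\rho)$ be a
top member and $\tau'$ a $d$-cell in a flat of $\tau$. By \eqref{eq:complete} there are a
unique $\rho' \in S_{\tau'}$ linked to $\rho$ and, up to scalars, a unique nonzero
$G_\tau \cap G_{\tau'}$-homomorphism $\iota : \rho \to \rho'$. For every $G$-representation
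$Y$, composition with $\iota$ is a bijection
\begin{equation}\label{eq:iota}
\Hom_{G_{\tau'}} (\rho',Y) \to \Hom_{G_\tau \cap G_{\tau'}} (\rho, \ep_{\tau'} Y) .
\end{equation}
For a $(d-1)$-cell $\sigma$ we put
\[
c_\sigma = \sum\nolimits_{\dim \tau = d ,\ \sigma \subset \overline \tau} \ep_\tau ,
\]
a central element of $\mc H (G_\sigma)$.

\begin{lem}\label{lem:wall}
Let $\sigma$ be a $(d-1)$-cell.
\enuma{
\item $c_\sigma$ acts on every $\kappa \in S_\sigma$ by a scalar larger than 1.
\item Let $(\tau,\rho)$, $(\tau',\rho')$ and $\iota$ be as above, where $\tau \neq \tau'$
have the common face $\sigma$. For every admissible $G$-representation $Y$, the equation
$\ep_{\tau'} \psi = \psi' \iota$ defines a bijection $\psi \mapsto \psi'$ from
$\Hom_{G_\tau}(\rho,Y)$ to $\Hom_{G_{\tau'}}(\rho',Y)$.
}
\end{lem}
\begin{proof}
(a) By purity $\ep_\tau \kappa \neq 0$ for some $d$-cell $\tau$ with face $\sigma$, so the
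scalar is at least 1. Suppose that it equals 1. Then the terms of $c_\sigma$ are mutually
orthogonal on $\kappa$, and their images form a system of imprimitivity. Hence
$\rho := \ep_\tau \kappa$ is irreducible and $\kappa \cong \Ind_{G_\tau}^{G_\sigma} \rho$.
So $\kappa$ is the only irreducible $G_\sigma$-representation containing $\rho$, that is,
$e_\rho \leq e_\kappa$. It follows that
$\ep_{\tau'} e_\rho = \ep_{\tau'} e_\kappa e_\rho = 0$ for every $d$-cell $\tau' \neq \tau$
with face $\sigma$. This contradicts \eqref{eq:complete}.\\
(b) The map is well-defined by \eqref{eq:iota}. Suppose that $\ep_{\tau'} \psi = 0$. By
Lemma \ref{lem:gate}.b, every $d$-cell $\tau'' \neq \tau$ with face $\sigma$ and
$\ep_{\tau''} \ep_\tau \neq 0$ is $G_\tau$-conjugate to $\tau'$. Therefore
$c_\sigma \psi = \ep_\tau \psi = \psi$, and (a) implies $\psi = 0$. So the map is injective.
By symmetry there is also an injection in the opposite direction, and both spaces have
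finite dimension.
\end{proof}

Let $V$ be an admissible $G$-representation generated by $S$, and write
$V_\sigma = \ep_\sigma V$. We orient the cells in a $G$-invariant way and denote the
incidence numbers by $[\tau : \sigma]$. The inclusions $V_\tau \subset V_\sigma$ for
$\sigma \subset \overline \tau$ make
\[
C_k = \bigoplus\nolimits_{\dim \sigma = k} V_\sigma \qquad (0 \leq k \leq d)
\]
into a chain complex of $G$-representations, with an augmentation $C_0 \to V$. Each $C_k$ is
a finite sum of representations $\ind_{G_\sigma}^G V_\sigma$, so it is finitely generated
and projective. It is also generated by $S$.

To study this complex we fix a top member $(\tau_0,\rho)$ with $\tau_0 \subset \mc A$, and
put
\[
E_\sigma = \Hom_{G_{\tau_0} \cap G_\sigma} (\rho, V_\sigma) .
\]
Every $G_{\tau_0}$-orbit of cells meets $\mc A$. By Lemma \ref{lem:gate}.b, $E_\sigma = 0$
for the cells of $\mc A$ outside $\mc A_{\tau_0}$. A point of $\mc A_{\tau_0}$ is determined
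by its distances to the points of $\tau_0$, so different cells of $\mc A_{\tau_0}$ lie in
different $G_{\tau_0}$-orbits. Frobenius reciprocity now gives
\begin{equation}\label{eq:flat}
\Hom_{G_{\tau_0}} (\rho, C_k) =
\bigoplus\nolimits_{\sigma \subset \mc A_{\tau_0} ,\ \dim \sigma = k} E_\sigma .
\end{equation}
In these terms the boundary map sends $E_{\sigma'}$ to $E_\sigma$, for $\sigma$ a face of
$\sigma'$ of codimension one, by $[\sigma' : \sigma]$ times the sum over the conjugates
under $(G_{\tau_0} \cap G_\sigma) / (G_{\tau_0} \cap G_{\sigma'})$. By Lemma
\ref{lem:gate}.a we have $(\ep_\sigma - \ep_{\sigma \tau_0}) e_\rho = 0$. Together with
\eqref{eq:gategroup} and Lemma \ref{lem:idem}.a this shows that
\begin{equation}\label{eq:Egate}
E_\sigma = E_{\sigma \tau_0} \quad \text{as spaces of linear maps } \rho \to V .
\end{equation}

\begin{thm}\label{thm:res}
$C_* \to V$ is a projective resolution.
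\end{thm}
\begin{proof}
By Proposition \ref{prop:crit}.a it suffices to prove exactness after applying
$\Hom_{G_{\tau_0}}(\rho,-)$, for every top member $(\tau_0,\rho)$ as above. For
$\sigma \subset \mc A_{\tau_0}$ let $\ell (\sigma)$ be the number of hyperplanes that
strictly separate $\sigma$ from $\tau_0$. This number does not increase when we pass to a
face, and it stays the same precisely when the gate $\sigma \tau_0$ stays the same. So
$\ell$ defines an increasing filtration of the complex \eqref{eq:flat}. The associated
graded complex is a direct sum over the open cells $\tau$ of $\mc A_{\tau_0}$. By
\eqref{eq:gategroup} and \eqref{eq:Egate}, the summand for $\tau$ is the relative cellular
chain complex of $(\overline \tau, F_\tau)$ with constant coefficients $E_\tau$, where
$F_\tau$ is the union of the faces $\sigma$ of $\tau$ with $\sigma \tau_0 \neq \tau$.

If $\tau \neq \tau_0$, then $F_\tau$ is the part of the boundary of the polytope
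$\overline \tau$ that is visible from a point of $\tau_0$. Radial projection from that point
identifies $F_\tau$ with a nonempty convex set. So $F_\tau$ is contractible and the summand
is acyclic. For $\tau = \tau_0$ the set $F_\tau$ is empty, and the homology is
$E_{\tau_0} = \Hom_{G_{\tau_0}} (\rho,V)$ in degree 0. The augmentation is the identity on
this space.
\end{proof}

\subsection{The dual complex}

Define a $G$-homomorphism $\delta : C_{d-1} \to C_d$ by
\[
\delta v = \big( [\tau : \sigma] \, \ep_\tau v \big)_\tau \qquad v \in V_\sigma ,
\]
with the convention $C_{-1} = 0$. Let $W$ be its cokernel, $j : C_d \to W$ the quotient map
and $j_\tau$ the restriction of $j$ to the summand $V_\tau$. For a $(d-1)$-cell $\sigma$ we
also consider the $G_\sigma$-representations
\[
Y_\sigma = \bigoplus\nolimits_{\dim \tau = d ,\ \sigma \subset \overline \tau} V_\tau
\qquad \text{and} \qquad W_\sigma = Y_\sigma / \delta V_\sigma .
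\]

\begin{prop}\label{prop:top}
Let $\tau_0$ be a $d$-cell.
\enuma{
\item $j_{\tau_0}$ is a bijection from $V_{\tau_0}$ to $\ep_{\tau_0} W$.
\item For every $(d-1)$-dimensional face $\sigma$ of $\tau_0$, the natural map
$V_{\tau_0} \to \ep_{\tau_0} W_\sigma$ is bijective.
}
\end{prop}
\begin{proof}
We may assume that $\tau_0 \subset \mc A$, and it suffices to check the claims after
applying $\Hom_{G_{\tau_0}}(\rho,-)$ for $\rho \in S_{\tau_0}$. In terms of \eqref{eq:flat},
the components of $\delta$ are the maps
$E_\sigma \to E_\tau : \phi \mapsto [\tau : \sigma] \ep_\tau \phi$. For the cells $\sigma$
of $\mc A_{\tau_0}$ consider
\[
\Phi_\sigma : E_{\tau_0} \to E_\sigma , \qquad \phi \mapsto \ep_\sigma \phi .
\]
We claim that all these maps are bijective. By \eqref{eq:Egate} and Lemma \ref{lem:gate}.a,
$\Phi_\sigma = \Phi_{\sigma \tau_0}$. So we only have to consider open cells $\tau'$, and we
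use induction on $\ell (\tau')$. If $\tau' \neq \tau_0$, then $\tau'$ has a face $\sigma$ of
dimension $d-1$ whose gate $\tau = \sigma \tau_0$ satisfies $\ell (\tau) < \ell (\tau')$.
We have
\begin{equation}\label{eq:step}
\ep_{\tau'} \ep_{\tau_0} = \ep_{\tau'} \ep_\sigma \ep_{\tau_0} =
\ep_{\tau'} \ep_\tau \ep_{\tau_0} ,
\end{equation}
so $\Phi_{\tau'}$ is the composition of $\Phi_\tau$ with the map $E_\tau \to E_{\tau'}$
given by $\ep_{\tau'}$. Let $\iota_1 : \rho \to \rho_1 \in S_\tau$ and
$\iota_2 : \rho_1 \to \rho_2 \in S_{\tau'}$ be as in \eqref{eq:iota}. In the notation of
Lemma \ref{lem:wall}.b, the map $E_\tau \to E_{\tau'}$ is
\[
\psi \iota_1 \mapsto \psi' \iota_2 \iota_1 \qquad \psi \in \Hom_{G_\tau} (\rho_1,V) .
\]
This formula is valid for any $G$-representation in place of $V$. If $\iota_2 \iota_1$ were
zero, we could apply it to $\mc H (G)$ and deduce from \eqref{eq:step} that
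$\ep_{\tau'} e_\rho = 0$, contrary to \eqref{eq:complete}. Hence $\iota_2 \iota_1$ is a
nonzero homomorphism for the group $G_{\tau_0} \cap G_{\tau'}$, which is contained in
$G_\tau$ by \eqref{eq:gategroup}. Now \eqref{eq:iota} and Lemma \ref{lem:wall}.b show that
$E_\tau \to E_{\tau'}$ is bijective. This proves the claim.\\
(a) The $\Phi_\sigma$ identify $\delta$ with the last coboundary map for the finitely
supported cellular cochains of $\mc A_{\tau_0} \cong \mathbb R^d$, with constant
coefficients $E_{\tau_0}$. The summand for any single $d$-cell maps isomorphically onto the
cokernel of that map.\\
(b) Let $\tau'$ be the other open cell of $\mc A_{\tau_0}$ with face $\sigma$. Then
$\Hom_{G_{\tau_0}} (\rho, W_\sigma)$ is the cokernel of a map
$E_\sigma \to E_{\tau_0} \oplus E_{\tau'}$ both of whose components are bijective.
\end{proof}

\section{The inner product}

We keep the notation of the previous section, and we assume in addition that $V$ is nonzero
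and unitary.

\begin{lem}\label{lem:local}
For every $(d-1)$-cell $\sigma$ there is a $G_\sigma$-invariant inner product on $W_\sigma$
such that all the maps $V_\tau \to W_\sigma$ are isometric.
\end{lem}
\begin{proof}
We endow $Y_\sigma$ with the orthogonal direct sum inner product, and we restrict $\delta$
to a map $V_\sigma \to Y_\sigma$. Then $\delta^* \delta = c_\sigma$. The operator $c_\sigma$
on $V_\sigma$ commutes with $G_\sigma$ and with all $\ep_\tau$. Its eigenspaces therefore
decompose $V_\sigma$, the $V_\tau$, $Y_\sigma$ and $W_\sigma$ compatibly, and we may treat
one eigenvalue $\lambda$ at a time. By Lemma \ref{lem:wall}.a we have $\lambda > 1$. As
$\lambda^{-1/2} \delta$ is an isometry, the $G_\sigma$-equivariant operator
\[
Q = (\lambda - 1)^{-1} (\lambda - \delta \delta^*)
\]
on $Y_\sigma$ is positive semidefinite with kernel $\delta V_\sigma$. The diagonal blocks of
$\delta \delta^*$ are identity operators, and hence so are those of $Q$. Thus
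$\langle Qy, y' \rangle$ is the required inner product.
\end{proof}

In the theory of frames this construction is known as the Naimark complement. For the
trivial representation of $SL_2 (\mathbb F)$, with residue field of size $q$, we have
$\lambda = q+1$. Up to orientations, the off-diagonal entries of $Q$ are then $-1/q$, which
is the value of the Iwahori-spherical matrix coefficient of the Steinberg representation at
a simple reflection.

\begin{thm}\label{thm:form}
The $G$-representation $W$ is nonzero and unitary. It is the complex conjugate of
$\Ext_G^d (V, C_c^\infty (G))$.
\end{thm}
\begin{proof}
By purity $V_\tau \neq 0$ for some $d$-cell $\tau$, so $W \neq 0$ by Proposition
\ref{prop:top}.a. The same proposition allows us to define, for $d$-cells $\tau$ and
$\tau'$,
\[
T_{\tau',\tau} = j_{\tau'}^{-1} \circ \ep_{\tau'} \circ j_\tau : V_\tau \to V_{\tau'} .
\]
Clearly $T_{\tau,\tau} = 1$. We claim that
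\begin{equation}\label{eq:adjoint}
T_{\tau',\tau}^* = T_{\tau,\tau'} .
\end{equation}
If $\tau$ and $\tau'$ do not lie in a common flat, both sides vanish by Lemma
\ref{lem:gate}.b. Suppose that they have a common face $\sigma$ of dimension $d-1$. The map
$W_\sigma \to W$ is $G_\sigma$-equivariant, so by Proposition \ref{prop:top}.b we may
compute $T_{\tau',\tau}$ in $W_\sigma$. For the inner product from Lemma \ref{lem:local},
$\ep_\tau$ and $\ep_{\tau'}$ act on $W_\sigma$ as the orthogonal projections onto isometric
copies of $V_\tau$ and $V_{\tau'}$. That proves \eqref{eq:adjoint} in this case. In general
we join $\tau$ to $\tau'$ by a segment in their flat which avoids the cells of dimension
less than $d-1$. Let $\tau = \tau_0, \tau_1, \ldots, \tau_n = \tau'$ be the $d$-cells on
this segment. By (S3)
\[
T_{\tau',\tau} = T_{\tau_n,\tau_{n-1}} \cdots T_{\tau_1,\tau_0} \quad \text{and} \quad
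T_{\tau,\tau'} = T_{\tau_0,\tau_1} \cdots T_{\tau_{n-1},\tau_n} ,
\]
and \eqref{eq:adjoint} follows.

Define a sesquilinear form on $C_d$ by
\[
h(v,v') = \langle T_{\tau',\tau} v, v' \rangle \qquad v \in V_\tau ,\ v' \in V_{\tau'} .
\]
It is $G$-invariant, and Hermitian by \eqref{eq:adjoint}. For $u \in C_d$ and
$v' \in V_{\tau'}$ we have $h(u,v') = \langle j_{\tau'}^{-1} \ep_{\tau'} j(u), v' \rangle$,
which depends only on $j(u)$. Hence $h$ descends to an invariant Hermitian form on $W$. It
is positive definite on $\ep_\tau W = j_\tau (V_\tau)$ for every $d$-cell $\tau$. By
Proposition \ref{prop:crit}.b it is positive definite on $W$.

By Theorem \ref{thm:res}, $\Ext_G^* (V,C_c^\infty (G))$ is the cohomology of
$\Hom_G (C_*, C_c^\infty (G))$. Here we take homomorphisms with respect to left translation,
and $G$ acts on the result through right translation. Evaluation at $1 \in G$ identifies
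$\Hom_G (C_k, C_c^\infty (G))$ with $\bigoplus_{\dim \sigma = k} V_\sigma^*$, the space of
linear forms on $C_k$ that are supported on finitely many cells. The inner product of $V$
identifies $V_\sigma^*$ with the complex conjugate of $V_\sigma$, and turns the restriction
map $V_\sigma^* \to V_\tau^*$ into $\ep_\tau$. So the last differential of this complex is
the complex conjugate of $\delta$.
\end{proof}

\section{The Aubert dual}

We now return to the group $L$. The following description of the duality is due to Bernstein
\cite[Section IV.5]{Ber2} and to Schneider and Stuhler \cite[Sections III.3 and IV.5]{ScSt}.
See also \cite{BBK,FrPr}.

\begin{thm}\label{thm:BSS}
Let $\pi$ be an irreducible $L$-representation. There is an integer $n$ such that
$\Ext_L^i (\tilde \pi, C_c^\infty (L)) = 0$ for $i \neq n$ and
$\Ext_L^n (\tilde \pi, C_c^\infty (L)) \cong \hat \pi$.
\end{thm}

\begin{thm}\label{thm:main}
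An irreducible $L$-representation $\pi$ is unitary if and only if $\hat \pi$ is unitary.
\end{thm}
\begin{proof}
As the duality is an involution, it suffices to prove one implication. Suppose that $\pi$ is
unitary. Evaluating the cocharacters of the split center of $L$ at a uniformizer, we obtain
a discrete central subgroup $\Lambda \cong \Z^k$. The group $L' = G \times \Lambda$ is open,
normal and of finite index in $L$. By Clifford theory $\tilde \pi |_G$ is a finite direct
sum of irreducible admissible unitary representations $V_1, \ldots, V_m$.

Since $C_c^\infty (L)$ is induced from $C_c^\infty (L')$, Frobenius reciprocity gives
\[
\Ext_L^i (\tilde \pi, C_c^\infty (L)) \cong \Ext_{L'}^i (\tilde \pi, C_c^\infty (L'))
\]
as $L'$-representations. The group $\Lambda$ acts on $\tilde \pi$ by a character $\chi$. The
Koszul resolution of $\chi$ shows that $\Ext_\Lambda^* (\chi, \C [\Lambda])$ is
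one-dimensional and concentrated in degree $k$. By Theorems \ref{thm:complete} and
\ref{thm:res}, each $V_s$ has a finitely generated projective resolution which comes from a
complete system, say of dimension $d_s$. Tensoring these resolutions with the Koszul
resolution, we obtain isomorphisms of $G$-representations
\[
\Ext_L^{i+k} (\tilde \pi, C_c^\infty (L)) \cong
\bigoplus\nolimits_{s=1}^m \Ext_G^i (V_s, C_c^\infty (G)) \qquad i \geq 0 .
\]
By Theorem \ref{thm:form}, $\Ext_G^{d_s} (V_s, C_c^\infty (G))$ is nonzero and unitary.
Theorem \ref{thm:BSS} then forces $d_s = n-k$ for all $s$, and shows that $\hat \pi$ has a
$G$-invariant inner product. The representations $\pi$ and $\hat \pi$ have the same central
character, so this inner product is $L'$-invariant. Its average over the finite group $L/L'$
is an $L$-invariant inner product.
\end{proof}

In particular the Aubert dual of every irreducible tempered representation is unitary. We
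conclude with a consequence for extensions. If $L$ has compact center, then a
square-integrable representation has no higher extensions with any irreducible tempered
representation, see \cite{OpSo2}. Among the unitary representations this always fails,
unless the representation is supercuspidal.

\begin{cor}
Suppose that $L$ has compact center. Let $\pi$ be an irreducible square-integrable
$L$-representation, and let $n$ be the dimension of the split center of the Levi subgroup
that carries its cuspidal support. Then there is an irreducible unitary $L$-representation
$\pi'$ with $\Ext_L^n (\pi,\pi') \neq 0$.
\end{cor}
\begin{proof}
By the duality theorem of \cite[Section III.3]{ScSt}, $\Ext_L^n (\pi, \hat \pi)$ is
one-dimensional. By Theorem \ref{thm:main} we may take $\pi' = \hat \pi$.
\end{proof}

\begin{thebibliography}{OpSo2}

\bibitem[AFMO]{AFMO} J.D. Adler, J. Fintzen, M. Mishra, K. Ohara,
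``Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms'',
preprint, 2024

\bibitem[AtMi]{AtMi} H. Atobe, A. M\'inguez,
``Unitary dual of $p$-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and
slightly beyond)'', preprint, 2025

\bibitem[Aub]{Aub} A.-M. Aubert,
``Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de
longueur finie d'un groupe r\'eductif $p$-adique'',
Trans. Amer. Math. Soc. \textbf{347} (1995), 2179--2189, and erratum,
\textbf{348} (1996), 4687--4690

\bibitem[BaCi]{BaCi} D. Barbasch, D. Ciubotaru,
``Unitary equivalences for reductive $p$-adic groups'',
Amer. J. Math. \textbf{135} (2013), 1633--1674

\bibitem[BaMo1]{BaMo1} D. Barbasch, A. Moy,
``A unitarity criterion for $p$-adic groups'',
Invent. Math. \textbf{98} (1989), 19--37

\bibitem[BaMo2]{BaMo2} D. Barbasch, A. Moy,
``Reduction to real infinitesimal character in affine Hecke algebras'',
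J. Amer. Math. Soc. \textbf{6} (1993), 611--635

\bibitem[Ber1]{Ber1} J. Bernstein,
``$P$-invariant distributions on $GL(N)$ and the classification of unitary representations
of $GL(N)$ (non-archimedean case)'',
pp. 50--102 in: \emph{Lie group representations II},
Lecture Notes in Mathematics \textbf{1041}, Springer-Verlag, 1984

\bibitem[Ber2]{Ber2} J. Bernstein,
\emph{Representations of $p$-adic groups},
lectures at Harvard University, written by K.E. Rumelhart, 1992

\bibitem[BBK]{BBK} J. Bernstein, R. Bezrukavnikov, D. Kazhdan,
``Deligne--Lusztig duality and wonderful compactification'',
Selecta Math. \textbf{24} (2018), 7--20

\bibitem[BeSa]{BeSa} M. Bestvina, G. Savin,
``Bounded contractions for affine buildings'',
Proc. Amer. Math. Soc. \textbf{148} (2020), 875--883

\bibitem[BKV]{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky,
``On the depth $r$ Bernstein projector'',
Selecta Math. \textbf{22} (2016), 2271--2311

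\bibitem[Ciu]{Ciu} D. Ciubotaru,
``Types and unitary representations of reductive $p$-adic groups'',
Invent. Math. \textbf{213} (2018), 237--269

\bibitem[CMO]{CMO} T. Crisp, E. Meir, U. Onn,
``A variant of Harish-Chandra functors'',
J. Inst. Math. Jussieu \textbf{18} (2019), 993--1049

\bibitem[Dat]{Dat} J.-F. Dat,
``Finitude pour les repr\'esentations lisses de groupes $p$-adiques'',
J. Inst. Math. Jussieu \textbf{8} (2009), 261--333

\bibitem[FrPr]{FrPr} D. Fratila, D. Prasad,
``Homological duality for covering groups of reductive $p$-adic groups'',
Pure Appl. Math. Q. \textbf{18} (2022), 1867--1950

\bibitem[Han]{Han} M. Hanzer,
``The unitarizability of the Aubert dual of strongly positive square integrable
representations'', Israel J. Math. \textbf{169} (2009), 251--294

\bibitem[JoWe]{JoWe} S. Johnson, M.H. Weissman,
``Types and collapse for cuspidal representations of groups acting on trees'',
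arXiv:2607.27590, 2026

\bibitem[KaPr]{KaPr} T. Kaletha, G. Prasad,
\emph{Bruhat--Tits theory: a new approach},
Cambridge University Press, 2023

\bibitem[Kat]{Kat} S.-I. Kato,
``Duality for representations of a Hecke algebra'',
Proc. Amer. Math. Soc. \textbf{119} (1993), 941--946

\bibitem[LLW]{LLW} B. Liu, C.-H. Lo, B. Wen,
``On corank 4 unitary representations of classical groups'',
arXiv:2603.22255, 2026

\bibitem[Lo]{Lo} C.-H. Lo,
``On unitary representations of $p$-adic $Sp_{2n}$ and $SO_{2n+1}$ of purely bad parity'',
arXiv:2610.41742, 2026

\bibitem[MeSo]{MeSo} R. Meyer, M. Solleveld,
``Resolutions for representations of reductive $p$-adic groups via their buildings'',
J. reine angew. Math. \textbf{647} (2010), 115--150

\bibitem[MoPr]{MoPr} A. Moy, G. Prasad,
``Unrefined minimal $K$-types for $p$-adic groups'',
Invent. Math. \textbf{116} (1994), 393--408, and
``Jacquet functors and unrefined minimal $K$-types'',
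Comment. Math. Helv. \textbf{71} (1996), 98--121

\bibitem[OpSo1]{OpSo1} E.M. Opdam, M. Solleveld,
``Homological algebra for affine Hecke algebras'',
Adv. Math. \textbf{220} (2009), 1549--1601

\bibitem[OpSo2]{OpSo2} E.M. Opdam, M. Solleveld,
``Extensions of tempered representations'',
Geom. Funct. Anal. \textbf{23} (2013), 664--714

\bibitem[ScSt]{ScSt} P. Schneider, U. Stuhler,
``Representation theory and sheaves on the Bruhat--Tits building'',
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{85} (1997), 97--191

\bibitem[Tad1]{Tad1} M. Tadi\'c,
``Classification of unitary representations in irreducible representations of general linear
group (non-archimedean case)'',
Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 335--382

\bibitem[Tad2]{Tad2} M. Tadi\'c,
\emph{Unitarizability in corank three for classical $p$-adic groups},
Mem. Amer. Math. Soc. \textbf{286}, 2023

\bibitem[Wei]{Wei} M.H. Weissman,
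``An induction theorem for groups acting on trees'',
Represent. Theory \textbf{23} (2019), 205--212

\end{thebibliography}
\end{document}
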